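\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\ii}{\mathbf i}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\dd}{\mathrm d}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Full dimensional KAM tori for wave equations]{Typical Small Solutions and Full Dimensional KAM Tori for Nonlinear Wave Equations in Any Dimension}
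\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37K55; Secondary 35B15, 35B35, 35L71}
\keywords{Almost periodic solution; full dimensional tori; polynomial decay; nonlinear wave equation}

\begin{abstract}
The nonlinear wave equation with a random Fourier multiplier is studied on a flat torus of any dimension. It is proved that each small initial datum of finite Sobolev regularity generates, with probability close to one, a global almost periodic solution, and that there are full dimensional invariant tori with polynomially decaying amplitudes. No separation or arithmetic property of the dispersion relation is assumed. The nonlinearity may depend on the space variable and may be energy supercritical.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $H=H_0(I)+\epsilon H_1(\varphi,I)$ be an analytic Hamiltonian with $n$ degrees of freedom and $\det\partial^2H_0\ne0$. The classical KAM theorem makes two assertions: invariant tori of the full dimension $n$ survive the perturbation, and they carry all initial data outside a set of small measure. For Hamiltonian PDEs, the theory started by Kuksin \cite{K87} and Wayne \cite{W} produces tori of finite dimension. In several space dimensions such tori are due to Bourgain \cite{BouB}, Eliasson and Kuksin \cite{EK}, Berti and Bolle \cite{BB}, among others. They carry very special solutions. The counterpart of the first assertion is the following problem of Kuksin \cite[Problem 7.1]{K04}.

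\vskip8pt
{\it Does a Hamiltonian PDE possess full dimensional tori whose actions decay only like a power?}
\vskip8pt

Adding one mode at a time gives tori with extremely fast decay; see P\"oschel \cite{P}, and \cite{NG} for beam equations in higher dimension. Bourgain \cite{Bou05} reached the decay $e^{-r|j|^{1/2}}$ for the 1D nonlinear Schr\"odinger equation (NLS) with a random multiplier. Cong, Liu, Shi and Yuan \cite{CLSY}, whose paper is the starting point of this one, obtained $e^{-r|j|^\theta}$ for $0<\theta<1$ and proved stability over a long time. Cong \cite{C} reached $e^{-r\ln^\theta|j|}$ with $\theta>2$. Bourgain's method was carried over to the 1D wave equation in \cite{CY} and to the $d$-dimensional NLS in \cite{CWW}. Sobolev tori on sparse sets of modes were found in \cite{BMP}. For the 1D NLS without parameters, infinite dimensional tori were constructed in \cite{BGR}, and full dimensional ones with very fast decay in \cite{BP}. Tong and Li \cite{TL} showed that Bourgain's Diophantine condition does not ensure persistence at polynomial decay.

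The counterpart of the second assertion asks for more.

\vskip8pt
{\it Is a typical small solution almost periodic, and hence stable for all time?}
\vskip8pt

The closest result is that of Biasco, Corsi, Gentile and Procesi \cite{BCGP}, who answer this positively for Gevrey data and the 1D NLS with a random convolution potential. For the wave equation on $\T^d$, $d\ge2$, the differences of the linear frequencies are dense, and the spectrum does not split into separated groups. In this case the results we know for general small data hold over long but finite times; see \cite{BFG,BBGI,FM}.

The aim of this paper is to answer both questions for wave equations in every dimension, in Sobolev regularity. Let $\T^d=(\mathbb R/2\pi\Z)^d$, and let $(\phi_j)_{j\in\Z^d}$ be the real trigonometric basis: $\phi_0=1$ and $\{\phi_j,\phi_{-j}\}=\{\sqrt2\cos j\cdot x,\sqrt2\sin j\cdot x\}$. Write $|j|=\max_i|j_i|$ and $\la j=1+|j|$. Consider
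\begin{equation}\label{eq}
u_{tt}+\Lambda^2u+f(x,u)=0,\qquad \Lambda\phi_j=\omega_j\phi_j,\qquad \omega_j=\Omega_j+\kappa\la j^{-a}\xi_j,
\end{equation}
where $\kappa>0$ and the $\xi_j$ are independent and uniform in $[0,1]$. We assume only that
\begin{equation}\label{hyp}
C^{-1}\la j^\alpha\le\Omega_j\le C\la j^\alpha,\qquad 0\le a<\alpha,
\end{equation}
and that $f=\sum_{i\ge2}f_i(x)u^i$ is real, with $\|f_i\|_{H^s}\le C_s^i$ for every $s$. The main example is
$$\Omega_j=(|\Theta j|_2^2+\mathfrak m)^{1/2},\qquad \Theta\in GL(d,\mathbb R),\quad \mathfrak m>0,\quad \alpha=1,$$
the Klein--Gordon equation on an arbitrary flat torus. The choice $a=0$ is the analogue of the multiplier in \cite{Bou05,CLSY}, and for $0<a<1$ the random perturbation is compact. Beam equations correspond to $\alpha=2$.

For $u=\sum u_j\phi_j$ put $z_j=u_j-\ii\dot u_j/\omega_j$, and let $h^r$ be the space with norm $\|z\|_r^2=\sum\la j^{2r}|z_j|^2$. This norm is equivalent to that of $(u,u_t)$ in $H^r\times H^{r-\alpha}$. The torus $\T^{\Z^d}$ has the product topology.

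\begin{theorem}\label{T1}
Given $r>d/2$, there are $s>r$ and $c,\epsilon_*>0$ with the following property. Let $0<\epsilon<\epsilon_*$, and let $(u_0,u_1)$ be any real initial datum of norm at most $\epsilon$ in $H^s\times H^{s-\alpha}$. Then, for $\xi$ in a set of probability at least $1-\epsilon^c$:
\begin{itemize}
\item[(1)] the solution of \eqref{eq} is global in $h^r$;
\item[(2)] it is almost periodic: $z(t)=\cW(\mu t)$, where $\cW:\T^{\Z^d}\to h^r$ is continuous, the $\mu_j$ are rationally independent, and $|\mu_j-\omega_j|\le\epsilon^c$;
\item[(3)] it stays close to a linear motion for all time:
$$\sup_{t\in\mathbb R}\big\|z(t)-\big(e^{\ii\mu_jt}z_j(0)\big)_j\big\|_r\le\epsilon^{1+c}.$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Let $r,s,c,\epsilon$ be as above, and let $0<z^0_j\le\epsilon\la j^{-s}$ for all $j$. With probability at least $1-\epsilon^c$, there are rationally independent $\mu_j$ and a continuous injective map $\cW:\T^{\Z^d}\to h^r$ such that:
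\begin{itemize}
\item[(1)] $t\mapsto\cW(\varphi+\mu t)$ solves \eqref{eq} for every $\varphi$;
\item[(2)] the amplitude of the $j$-th oscillation satisfies, with $C$ independent of $j$,
$$C^{-1}z_j^0\le\Big|\int\cW_j(\varphi)e^{-\ii\varphi_j}\,\dd\varphi\Big|\le Cz_j^0 .$$
\end{itemize}
In particular, $z_j^0=\epsilon\la j^{-s}$ gives a full dimensional torus with polynomial decay.
\end{theorem}

\begin{corollary}\label{cor}
Let $\mathbb Q$ be any Borel probability measure on $H^s\times H^{s-\alpha}$, for instance a Gaussian one. For almost every $\xi$ and $\mathbb Q$-almost every $(u_0,u_1)$, the solution with datum $2^{-i}(u_0,u_1)$ is global and almost periodic for all large $i$.
\end{corollary}

\begin{remark}
The power and the sign of the nonlinearity are free, so global existence is a genuine part of Theorem \ref{T1}. There are three limitations. The exponent $s$ is large compared with $r$. The condition $a<\alpha$ means that the random part of $\Lambda^2$ has positive, though arbitrarily small, order; a bounded potential ($a=\alpha$) is not covered. Finally, the proof uses the smoothing factor $\Lambda^{-1}$ in front of $f$, so it does not apply to the NLS.
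\end{remark}

\begin{remark}
The proof has two main points.

First, no Diophantine condition is imposed. Series are measured in $\ell^\sigma$ with $\sigma$ very small, and the resonant harmonics are left in the remainder. If each is resonant with probability $t$, Markov's inequality makes the norm of the resonant part about $t^{1/\sigma}$ times smaller. This beats the small divisors and does not consume the decay of the coefficients, which is why polynomial decay can be reached.

Second, a high mode $j$ resonates with a neighbour with probability about $\la j^{a-\alpha}$. For the wave equation this is never summable, so these resonances cannot be excluded. They form clusters of bounded size, which we diagonalize. The resulting frequency map may have critical points, but it is non-degenerate at a finite order.

Several ideas come from earlier work: the use of Cartesian coordinates \cite{Bou05}, the successive activation of modes \cite{P}, the parametrization by the initial datum \cite{BCGP}, Newton's method for an embedding with a moving frame \cite{L}, fractional moments \cite{AM}, the sparseness of resonant sites \cite{FS}, Cartan type estimates \cite{BouB}, and R\"ussmann's non-degeneracy condition \cite{R}.
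\end{remark}

\section{The Norm of the Series}

\subsection{Parameters}
Fix $1<\chi\le1.1$ with $\chi a<\alpha$, and put
\begin{gather*}
\delta=\frac{\chi-1}{10},\qquad\beta=\frac{\alpha-\chi a}5,\qquad p=\Big\lceil\frac{4d+2}\beta\Big\rceil+2,\qquad K=(2p)!,\\
\tau_0=100d/\delta,\qquad b=2p(\tau_0+3d)+3.
\end{gather*}
Exponents denoted by $\tau,\tau_1,\tau_2,\dots$ depend only on $d,\alpha,a,\chi$. The remaining parameters are chosen in this order:
\begin{itemize}
\item[(a)] a large integer $n_0$, and $m=n_0+2$, $h=\frac{\chi-1}{m+5}$, $B=n_0^2$, $B'=n_0^4$;
\item[(b)] a large $A$, depending on $n_0$ and $r$, and
$$\sigma=\tau_0/A,\quad M=\tfrac14A\chi^{-n_0},\quad S=3A/h,\quad s=S+d/\sigma+2A+1;$$
\item[(c)] a small $\epsilon$, and $L_0$ defined by $L_0^{-3A/2}=C_*\epsilon$, with $C_*$ a large constant.
\end{itemize}
An exponent $C$, as in $L^C$, may depend on $n_0$ but never on $A$. Multiplicative constants $c,C$ may depend on everything except $\epsilon$, the datum, and the step of the iteration.

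Let $L_n=L_0^{\chi^n}$ and $\eta_n=L_n^{-A}$ for $n\in\Z$. In step $n$ we write $L=L_n$, $\eta=\eta_n$, $L_+=L_{n+1}$, and use the \emph{levels} and radii
$$L_{(i)}=L^{1+ih}\quad(0\le i\le m+5),\qquad \Gamma_i=2^{m+2-i}L_+\quad(0\le i\le m).$$
Thus $L_{(m+5)}=L_+$. The superscript $\flat$ refers to the earlier stage $n^\flat=n-n_0$. By (a), a power of $L^\flat$ whose exponent is polynomial in $n_0$ is an arbitrarily small power of $L$. Note that $L^{-M}=(\eta^\flat)^{1/4}$.

We take $\omega$ as the random variable. A \emph{box of level} $L'$ is a product of intervals, of length between $L'^{-B}$ and $2L'^{-B}$ for $|j|\le L'^2$, and equal to the whole range of $\omega_j$ for the other $j$. Each box is partitioned into boxes of the next level. Fractions of a box refer to the probability measure.

\subsection{Series}
We use signed indices $k=(j,\pm)$, with $-k=(j,\mp)$, $|k|=|j|$, $\omega_k=\pm\omega_j$ and $\be_k=\pm\be_j$, where $(\be_j)$ is the standard basis of the integer vectors. Let $e_k$ be the coordinate vectors of the phase space. Put
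$$\dd(k,k')=\dd(j,j')=\min(|j-j'|,|j+j'|).$$
With $z_{(j,+)}=z_j$ and $z_{(j,-)}=\overline{z_j}$, equation \eqref{eq} becomes $\dot z=\ii X(z)$, where
$$X(z)_k=\omega_kz_k+\omega_k^{-1}\big(f(\cdot,u),\phi_j\big)_{L^2},\qquad u=\tfrac12\sum_kz_k\phi_j .$$
Its derivative is $\cA=\diag(\omega_k)+\diag(\omega_k^{-1})\cV$, with $\cV_{kk'}=\frac12(\partial_uf\,\phi_{j'},\phi_j)_{L^2}$.

At each moment a finite ball of sites $j$ is \emph{active}. An active site carries two complex variables $\zeta_{(j,\pm)}$, with product $I_j$. For an integer vector $\ell$ supported on the active sites, let
$$\zeta^\ell=\prod_j\zeta_{(j,\operatorname{sgn}\ell_j)}^{|\ell_j|},\qquad|\ell|=\sum_j|\ell_j|.$$
A \emph{series} is a sum $F=\sum_\ell F^\ell(I,\omega)\zeta^\ell$, and $F^\ell\zeta^\ell$ is its term of \emph{weight} $\ell$. Weights add under multiplication.

Let $Q$ be a box, and let $q_k(\omega)$, for active $k$, be holomorphic functions with $|q_k|\le\frac12$. Put $I_j^*=q_{(j,+)}q_{(j,-)}$. At level $L'$ the coefficients are holomorphic on the complex domain
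$$\mathcal D_{L'}=\big\{(I,\omega):\ \operatorname{dist}_\infty(\omega,Q)<L'^{-B},\ |I-I^*(\omega)|_\infty<L'^{-B'}\big\}.$$

\begin{definition}
For a scalar series $F$, a vector $Y=(Y_k)$ of series, and a matrix $U$ with columns $U_k$, set
\begin{gather*}
\|F\|^\sigma=\sum_\ell\Big(\sup_{\mathcal D_{L'}}|F^\ell|\,(1+1/L')^{|\ell|}\Big)^\sigma,\\
\|Y\|_{k_0}^\sigma=\sum_k\|Y_k\|^\sigma\big(1+\dd(k,k_0)/L'\big)^{S\sigma},\qquad\|U\|=\sup_k\|U_k\|_k.
\end{gather*}
We allow $k_0=\emptyset$, with $\dd(k,\emptyset)=|k|$, and then write $\|Y\|$.
\end{definition}

The $\sigma$-th powers of these quantities are subadditive, and they decrease when the level increases. A sum of $N$ terms therefore costs at most a factor $N^{1/\sigma}$.

\begin{lemma}\label{norm}
\begin{itemize}
\item[(i)] $\|FF'\|\le\|F\|\|F'\|$ and $\|UY\|_{k_0}\le\|U\|\|Y\|_{k_0}$. Substituting $\zeta=q(\omega)$ does not increase the norms.
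\item[(ii)] Pass from level $L'$ to a level $L''\ge2L'$. The derivative $\partial_k=\partial/\partial\zeta_k$ costs a factor $CL'^{B'}$, and multiplying each $F^\ell$ by $|\ell|$ costs $CL'$. The part with $|\ell|>L'^2$ gains $e^{-L'/4}$. The part of a vector with $\dd(k,k_0)\ge L''$ gains $(2L'/L'')^S$; for consecutive levels of step $n$ this is at most $\eta^2$.
\item[(iii)] If $\|W\|$ and $\|Y\|$ are small, then
\begin{gather*}
\|X(W+Y)-X(W)-\cA(W)Y\|\le C\|Y\|^2,\\
\|\cA(W+Y)-\cA(W)\|\le C\|Y\|,\qquad \sum_\ell\|\cV^\ell(W)\zeta^\ell\|^\sigma\le C\|W\|^\sigma .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
The product $\zeta^\ell\zeta^{\ell'}$ is $\zeta^{\ell+\ell'}$ times a monomial in $I$, and $|I_j|\le1$. The spatial weight is submultiplicative. This gives (i).

For (ii), the derivative $\partial_k(F^\ell\zeta^\ell)$ has weight $\ell-\be_k$ and is bounded by Cauchy's estimate in $I$. The other claims follow by comparing the weights at the two levels.

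For (iii), $\phi_i\phi_j$ is a bounded combination of at most two $\phi_{j'}$, with $\dd(j,j')\le|i|$. Hence multiplication by a function is a matrix whose norm is at most $C$ times the norm of the function, and this holds for each weight separately. Since $(s-S)\sigma>d$, the norm of $f_i$ is at most $C^i$. Now sum the power series.
\end{proof}

Identities that involve unbounded diagonal operators are read coefficient by coefficient.

\section{The Homological Equations}

\subsection{Derivation of the homological equations}
An \emph{approximation} on a box consists of the active set, the point $q(\omega)$, scales $\rho_k=\rho_{-k}>0$ for active $k$, a vector series $W$, frequencies $\mu_k(I,\omega)$ for all $k$, and a matrix series $U$, called the \emph{frame}. For active $k$ we always have
$$U_k=\rho_k^{-1}\partial_kW .$$
All coefficients are real for real $(I,\omega)$, and
$$W_{-k}^{-\ell}=W_k^\ell,\qquad U^{-\ell}_{-k',-k}=U^\ell_{k'k},\qquad\mu_{-k}=-\mu_k,\qquad q_{-k}=\overline{q_k}\ \text{ for real }\omega.$$
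These symmetries express reality and reversibility. Every operation below preserves them. We write $\mu_j=\mu_{(j,+)}$ and $\hat\mu_j(\omega)=\mu_j(I^*(\omega),\omega)$.

Let $\cZ=\sum_{k\text{ active}}\mu_k\zeta_k\partial_k$. It multiplies the term of weight $\ell$ by $\mu\cdot\ell$. Put
$$\cN_{k'k}=\frac{\rho_{k'}}{\rho_k}\,\zeta_{k'}\,\partial_k\mu_{k'}\quad\text{for active }k,k',$$
and $\cN_{k'k}=0$ otherwise. The errors of the approximation are
$$E=X(W)-\cZ W,\qquad \cR=\cA U-\cZ U-U(\diag\mu+\cN),\qquad\cA=\cA(W).$$
Differentiating $E$ gives
\begin{equation}\label{tan}
\cR_k=\rho_k^{-1}\partial_kE\qquad\text{for active }k.
\end{equation}
For inactive $k$ we have $\cR_k=(\cA-\cZ-\mu_k)U_k$. Moreover $\cN^2=0$, because $\zeta_k\partial_k\mu_{k'}$ is even in $k$ while $\mu_k$ is odd.

Let $k_0$ be inactive or $\emptyset$, with $\mu_\emptyset=0$ and $\be_\emptyset=0$. Then
\begin{equation}\label{conj}
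(\cA-\cZ-\mu_{k_0})(UY)=\cR Y-U\mathcal L_{k_0}Y,\qquad\mathcal L_{k_0}=\cZ+\mu_{k_0}-\diag\mu-\cN .
\end{equation}
The homological equation is $\mathcal L_{k_0}Y=G$. Call $\bn=\ell+\be_{k_0}-\be_k$ the \emph{charge} of a term of weight $\ell$ in the component $k$. The matrix $\cN$ preserves the charge. On terms of charge $\bn$ the operator $\mathcal L_{k_0}$ equals $\bn\cdot\mu-\cN$, whose inverse is
\begin{equation}\label{inv}
(\bn\cdot\mu)^{-1}+(\bn\cdot\mu)^{-2}\cN .
\end{equation}

\subsection{The solutions of the homological equations}
In this subsection the approximation is defined on a box $Q$ of level $L'=L_{(i)}$. We assume the following two properties, which are verified in Lemma \ref{ND}.

\begin{itemize}
\item[(A1)] The approximation depends only on the $\omega_j$ with $|j|\le L^2$. Also $\|U^{\pm1}\|\le L^C$, $\|\cN\|\le1$ and $|\mu_k-\omega_k|\le1$.
\item[(A2)] Let $\bn$ be real and supported in $|j|\le L^2$, with $|\bn|_\infty=1$. At each point of $Q$ there is a real direction $v$ with $|v|_\infty\le1$ such that
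$$\max_{1\le l\le K}|\partial_v^l(\bn\cdot\hat\mu)|\ge L^{-\tau_2}.$$
Within distance $\frac12L'^{-B}$ of $Q$, we have $|\partial_v^{K+1}(\bn\cdot\hat\mu)|\le L^{\tau_2}$ for all complex $v$ with $|v|_\infty\le1$.
\end{itemize}

\begin{lemma}\label{small}
Let $\bn\neq0$ be an integer vector supported in $|j|\le L^2$. Outside a fraction $L^{-b}$ of $Q$, the sub-boxes of level $L_{(i+1)}$ satisfy $|\bn\cdot\mu|\ge L^{-2KB}$ on their whole complex domain.
\end{lemma}

\begin{proof}
Divide $\bn$ by $|\bn|_\infty\ge1$. Let $P$ be the Taylor polynomial of degree $K$ of $\bn\cdot\hat\mu$ at the centre of $Q$, and let $\Sigma=\sup_Q|P|$. By (A2) and the equivalence of norms on polynomials of one variable,
$$\Sigma\ge cL^{-\tau_2}L'^{-KB}.$$
On the domains of the sub-boxes, (A2) also gives $|\bn\cdot\hat\mu-P|\le CL^{2\tau_2-B}\Sigma$.

We use the Brudnyi--Ganzburg inequality \cite{BG}: for a real polynomial of degree at most $K$ on a convex body in $\mathbb R^N$, the set $\{|P|\le t\sup|P|\}$ has relative measure at most $4Nt^{1/K}$. Take $t=L^{-hB/2}$ and $N\le L^{3d}$. Since $hB\to\infty$ with $n_0$, the sub-boxes contained in this set fill a fraction at most $L^{-b}$.

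By polarization, $|P|\le C_K\Sigma$ on the complex polydisc with twice the radii of $Q$, independently of $N$. So $P$ varies by at most $CL^{-hB}\Sigma$ on the domain of a sub-box. By Cauchy's estimate in $I$, on this domain
$$|\bn\cdot(\mu-\hat\mu)|\le CL^{3d-hB'}.$$
All three errors are much smaller than $t\Sigma$. Thus $|\bn\cdot\mu|\ge t\Sigma/2\ge L^{-2KB}$ on each remaining sub-box.
\end{proof}

\begin{lemma}\label{hom}
Let $2L_+\le\Gamma\le\Gamma_0$. Let at most $L^{3d}$ vector series $G$ be given, each with an index $k_0$ which is $\emptyset$, or is inactive with $|k_0|\le\Gamma/2$. Outside a fraction $L^{-1}$ of $Q$, on each sub-box of level $L_{(i+1)}$, all of them decompose as
$$G=G^0+\mathcal L_{k_0}Y+G',\qquad\|Y\|_{k_0}\le L^C\|G\|_{k_0},\qquad\|G'\|_{k_0}\le\eta\|G\|_{k_0}.$$
Here $G^0$ is the part of charge zero, $Y$ is supported in $|k|\le\Gamma$, and the right hand sides are taken at level $L_{(i)}$.
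\end{lemma}

\begin{proof}
Put into $G'$ the components with $|k|>\Gamma$. By Lemma \ref{norm}(ii) they gain the factor $\eta^2$. On a given sub-box, put into $G'$ also the terms whose charge $\bn\ne0$ fails the bound of Lemma \ref{small}. Apply \eqref{inv} to the other terms of nonzero charge. This defines $Y$.

The number $\|G\|_{k_0}^\sigma$ is a sum of nonnegative contributions of the individual terms, and these do not depend on the sub-box. Each term fails on a fraction at most $L^{-b}$. So the sum over the failing terms has mean at most $L^{-b}\|G\|_{k_0}^\sigma$. By Markov's inequality it exceeds
$$\eta^{2\sigma}\|G\|^\sigma_{k_0}=L^{-2\tau_0}\|G\|_{k_0}^\sigma$$
on a fraction at most $L^{2\tau_0-b}$. Take the union over all $G$. On the remaining sub-boxes $\|G'\|_{k_0}\le2^{1/\sigma}\eta^2\|G\|_{k_0}$.
\end{proof}

\section{The Resonant Clusters}

In step $n$ the frame has to be extended to the shell $L/4\le|j|\le\Gamma_0$. For this we use the approximation of stage $n^\flat$, on a box $Q^\flat$. It depends only on the \emph{low} variables $\omega_j$, $|j|\le R$, where
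$$R=(L^\flat)^2.$$
Inside $Q^\flat$ the other variables, called \emph{high}, are still independent and have their full range. Put $\gamma_*=L^{3\beta-\alpha}$.

\begin{proposition}\label{clus}
Let $n^\flat\ge1$. Assume that the approximation of stage $n^\flat$ satisfies {\rm(A1)}, {\rm(A2)} and $\|W^\flat\|\le\eta_0^{1/2}$. There is a set $\mathcal E\subset Q^\flat$ of relative measure at least $1-1/L^\flat$ with the following property. For each $\omega^0\in\mathcal E$, the shell is covered by disjoint \emph{clusters} $\cC$, each meeting the shell, such that:
\begin{itemize}
\item[(1)] A cluster has fewer than $p$ sites and diameter at most $pR^2$. A ball of radius $R^3$ contains fewer than $p$ sites of clusters with more than one site.
\item[(2)] For $k=(j,\pm)$ with $j\in\cC$, there are a column $U_k^\circ$ and a frequency $\mu_k^\circ$, holomorphic for $|\omega-\omega^0|_\infty<L^{-\tau_1}$ and $|I-I^{*\flat}(\omega)|_\infty<L^{-\tau_1}$. On this domain, with the weights of level $L$,
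$$|\mu_k^\circ-\omega_k|\le\gamma_*,\qquad\|(\cA^\flat-\cZ^\flat-\mu_k^\circ)U^\circ_k\|_k\le L^C\eta^\flat .$$
The column has components within distance $R$ of $\cC$ and weights $|\ell|\le R^2$. Both objects depend only on the low variables and on the $\omega_{j'}$ with $\dd(j',\cC)\le R$.
\item[(3)] These columns are those of $(1+T)O$, where $O$ is block diagonal with respect to the clusters, $\|O^{\pm1}\|\le L^{\tau_1}$ and $\|T\|\le L^{-\beta}$. The weight zero coefficient of $U^\circ_{kk}$ has modulus between $c$ and $C$.
\item[(4)] There are integer vectors $\ell_j$, $j\in\cC$, such that at $I=I^{*\flat}(\omega)$ the numbers $\mu_j^\circ-\hat\mu^\flat\cdot\ell_j$ are the eigenvalues of a matrix
$$H=\diag(\omega_j-\hat\mu^\flat\cdot\ell_j)+O(\la j^{-\alpha}),$$
whose diagonal entries differ by less than $1$. The matrix $H$ stays holomorphic, with the same bound, when the high variables move by at most $c\gamma_*$.
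\end{itemize}
\end{proposition}

\begin{proof}
In this proof $\cV=\cV(W^\flat)$ and $\mu=\mu^\flat$. In Steps 1 and 2, $\mu$ is evaluated at $I^{*\flat}(\omega)$.

\textbf{Step 1. The low frequencies.} Let $\pi^1_\ell=\|\cV^\ell\zeta^\ell\|^\sigma$, at level $L^\flat$. By Lemma \ref{norm}(iii), $\sum\pi^1_\ell\le\frac12$. Hence
$$\pi=\sum_{i\ge0}(\pi^1)^{*i}$$
is an even measure of mass at most $2$, with $\pi_0\ge1$. Put $\theta=(\eta^\flat)^\sigma R^{-d}=(L^\flat)^{-\tau_0-2d}$. Call $\ell$ \emph{heavy} if $\pi_\ell\ge\theta$ and $|\ell|\le R$. There are at most $2/\theta$ heavy vectors.

We apply Lemma \ref{small} at stage $n^\flat$, noting that $2\gamma_*<(L^\flat)^{-2KB}$. With Markov's inequality it shows that, outside a fraction $(L^\flat)^{-2}$ of $Q^\flat$,
\begin{equation}\label{low}
\sum_{\ell\ne0,\ |\mu\cdot\ell|\le2\gamma_*}\pi^{*2p}_\ell<\theta^{2p}.
\end{equation}
This has two consequences.
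\begin{itemize}
\item[(a)] A nonzero sum $\ell$ of at most $2p$ heavy vectors has $|\mu\cdot\ell|>2\gamma_*$. Indeed $\pi_\ell^{*2p}\ge\theta^{2p}$.
\item[(b)] The non-heavy $\ell$ with $|\ell|\le R$ and $\mu\cdot\ell$ in a given interval of length $\gamma_*$ have total $\pi$-mass $x\le2\theta$. Indeed, splitting $x^2$ into diagonal and off-diagonal terms gives $x^2\le\theta x+\theta^{2p}$.
\end{itemize}

\textbf{Step 2. The clusters.} Consider the sites with $L/8\le|j|\le2\Gamma_0$. Call $j\ne j'$ \emph{close} if $\dd(j,j')\le R^2$ and
\begin{equation}\label{close}
|\omega_j-\omega_{j'}+\mu\cdot\ell|\le\gamma_*\quad\text{for some heavy }\ell.
\end{equation}
Call a site \emph{singular} if it belongs to a close pair. Given all the variables except $\omega_j$, the probability of \eqref{close} is at most $C\theta^{-1}\gamma_*L^{\chi a}=C\theta^{-1}L^{-2\beta}$.

If a ball of radius $R^3$ contains $p$ singular sites, then the close pairs in the doubled ball contain a forest with $\lceil p/2\rceil$ edges. Integrate over the leaves one at a time. The probability that this happens for some ball is at most
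$$L^{2d}\big(CR^{6d}\theta^{-1}L^{-2\beta}\big)^{\lceil p/2\rceil}\le L^{2d-\beta p/2}\le L^{-1}.$$
We exclude this event.

Partition $Q^\flat$ into \emph{cells}, with sides between $L^{-\alpha-2}$ and $2L^{-\alpha-2}$ in the variables $|j|\le2\Gamma_0$. In each cell that is not entirely excluded, fix a non-excluded point $\omega^*$. The following choices are made at $\omega^*$.

Split the singular sites into \emph{groups}, the components for the relation $\dd\le R^2$. A group has fewer than $p$ sites. By (a), each ordered close pair has only one $\ell$ in \eqref{close}, so a group produces at most $p^2$ numbers on the left of \eqref{close}. Choose $\gamma=\gamma_*(10p)^{-i}$, with $1\le i\le p^2+1$, so that none of them lies in $(\gamma,10p\gamma]$. Link two sites of the group if their number is at most $\gamma$. The components of this graph are clusters. A non-singular site is a cluster by itself, with $\gamma=\gamma_*/(10p)$. We keep the clusters that meet the shell. Then (1) holds.

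For a pair $\sy=(\ell,k)$ put $D_\sy=\omega_k-\mu\cdot\ell$. Fix a cluster $\cC$. Add up the heavy vectors along a spanning tree to obtain $\ell_j$, $j\in\cC$, with $\ell_j=0$ at the root. The pairs $\sx_j=(\ell_j,(j,+))$ then satisfy $|D_{\sx_j}-D_0|<p\gamma$, where $D_0$ is the value at the root. We claim:
\begin{equation}\label{light}
\begin{gathered}
\text{if }\sy=(\ell_j+\ell,k'),\ \ell\text{ is heavy},\ \dd(k',j)\le R\text{ and }|D_\sy-D_0|<4p\gamma,\\
\text{then $\sy$ is one of the }\sx_{j'}.
\end{gathered}
\end{equation}
Indeed, $k'=(j',+)$, because $|\mu\cdot(\ell_j+\ell)|\ll L^\alpha$. If $j'=j$, then $\ell=0$ by (a). Otherwise $j,j'$ are close, with number at most $5p\gamma$, hence at most $\gamma$. So $j'\in\cC$, and (a) gives $\ell_j+\ell=\ell_{j'}$.

\textbf{Step 3. Decoupling a cluster.} Consider the Floquet matrix
$$\mathcal K_{\sy\sy'}=D_\sy\delta_{\sy\sy'}+\omega_k^{-1}\cV^{\ell-\ell'}_{kk'}\zeta^{\ell-\ell'},\qquad\sy=(\ell,k),\quad\sy'=(\ell',k').$$
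Its entry $(\sy,\sy')$ has weight $\ell-\ell'$, and this property is stable under products. Traces and determinants of such matrices are functions of $(I,\omega)$.

Let $\mathcal B$ consist of the $\sx_j$, and of the $\sy=(\ell,k)$ such that $|D_\sy-D_0|\ge4p\gamma$ at $\omega^*$ and, for some $j\in\cC$, $\dd(k,j)\le R$ and $|\ell-\ell_j|\le R$. Let $\mathcal K_{\mathcal B}$ be the restriction of $\mathcal K$ to this finite set. Let $\Pi$ be the coordinate projection onto the $\sx_j$.

Now let $I$ and the low variables move by at most $L^{-\alpha-1}$, and the high variables by at most $c\gamma_*$. Each $D_\sy$, $\sy\in\mathcal B$, moves by at most $\gamma/5$. It therefore stays at distance at least $\gamma$ from the fixed circle $|\lambda-D_0|=2p\gamma$. Since $|\omega_k^{-1}|/\gamma\le CL^{-3\beta}$, the Riesz projection
$$\mathcal P=\frac1{2\pi\ii}\oint(\lambda-\mathcal K_{\mathcal B})^{-1}\dd\lambda$$
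is given by a Neumann series and is close to $\Pi$. Put $\Phi=\mathcal P\Pi(\Pi\mathcal P\Pi)^{-1}$ and $H=\Pi\mathcal K\Phi$. Then $\Pi\Phi=1$ and $\mathcal K_{\mathcal B}\Phi=\Phi H$. At $\zeta=q^\flat(\omega)$ the matrix $H$ has the form stated in (4).

Let $|\cV|$ be the matrix of the norms of the entries $\cV_{kk'}^{\ell-\ell'}\zeta^{\ell-\ell'}$. The Neumann series give the entrywise majorant
\begin{equation}\label{maj}
|\Phi-\Pi|\le\sum_{i\ge1}\big(L^{-2\beta}|\cV|\big)^i .
\end{equation}
Extend $\Phi$ by zero outside $\mathcal B$. The residual $\mathcal K\Phi-\Phi H$ is supported on $\sy\notin\mathcal B$, and is majorized by $C\sum_{i\ge1}|\cV|^i$. So in its $j$-th column, the entries with $\sy=(\ell_j+\ell,\cdot)$ contribute at most $C\pi_\ell$ to the $\sigma$-th power of the norm at level $L^\flat$.

At level $L$, the entries with $\dd(k,j)>R$ or $|\ell|>R$ have norm at most $C\eta^\flat$, by Lemma \ref{norm}(ii). In every other entry $|D_\sy-D_0|<4p\gamma$ at $\omega^*$, and $\ell$ is not heavy, by \eqref{light}. There are $O(R^d)$ values of $k$. By (b), these entries contribute at most $CR^d\theta=C(\eta^\flat)^\sigma$. Thus
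\begin{equation}\label{res}
\text{each column of $\mathcal K\Phi-\Phi H$ has norm at most $C\eta^\flat$ at level $L$.}
\end{equation}

\textbf{Step 4. Diagonalization.} For real $\omega$ and $\zeta=q^\flat(\omega)$, the matrix $\diag(\omega_k)\mathcal K_{\mathcal B}$ is Hermitian. Hence $H$ is self-adjoint for the form $\Phi^*\diag(\omega_k)\Phi$. By \eqref{maj} this form is $\diag(\omega_j)_{j\in\cC}+o(\la j^\alpha)$, so it is positive. The eigenvalues of $H$ are therefore real.

Choose a direction $v$ supported on $\cC$ whose entries are distinct multiples of $1/p$ in $(0,1]$. On each line in this direction apply Lemma \ref{alg}, with $y=0$, $t_0=c\gamma_*$, $g=L^{-\alpha-2d-4}$, to the difference of two eigenvalues. Outside a set of length at most $2Kg$ on the line, all gaps of $H$ are at least $L^{-\tau}$. The exceptional set is a fraction at most $CgL^{\alpha+2}$ of the cell. There are at most $L^{2d}$ clusters. Let $\mathcal E$ be the union of the non-excluded cells with these exceptional sets removed. It has the stated measure.

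Fix $\omega^0\in\mathcal E$. The characteristic polynomial of $H-D_0$ has bounded holomorphic coefficients, which are real on real points. So on a ball of radius $L^{-\tau_1}$ the eigenvalues $\lambda_l$ are simple, holomorphic and real on real points. The projections
$$\Pi_l=\prod_{l'\ne l}\frac{H-\lambda_{l'}}{\lambda_l-\lambda_{l'}}$$
have norm at most $L^\tau$.

At $\omega^0$ and $\zeta=q^\flat(\omega^0)$, expand $1=\det(\sum_l\Pi_l)$ by columns. The $\Pi_l$ have rank one, so only bijections between eigenvalues and columns contribute. Hence the eigenvalues can be labelled by $j\in\cC$ in such a way that the matrix $O_{j'j}=(\Pi_j)_{j'j}$ has $|\det O|\ge1/p!$. At this point the $\Pi_j$ are orthogonal projections for the form above, so the columns of $O$ are bounded. By Hadamard's inequality they are also bounded below. The pairing of the $j$-th column with the $j$-th coordinate vector equals the squared norm of this column. Therefore $c\le|O_{jj}|\le C$.

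The functions $\det O$ and $O_{jj}$ have weight zero. After enlarging $\tau_1$, the bounds on them persist on the whole ball, and Cramer's rule bounds $O^{-1}$.

For $k=(j,+)$ define
$$U_k^\circ=\sum_{\sy=(\ell,k')}(\Phi O)_{\sy j}\,e_{k'},\qquad\mu_k^\circ=\lambda_j+\mu\cdot\ell_j,$$
and define $U^\circ_{-k}$ and $\mu^\circ_{-k}$ by symmetry. The coefficient $(\Phi O)_{\sy j}$ has weight $\ell-\ell_j$. Consequently $(\cA^\flat-\cZ^\flat-\mu^\circ_k)U_k^\circ$ is the $j$-th column of $(\mathcal K\Phi-\Phi H)O$. Now \eqref{res} gives (2), and \eqref{maj} gives (3).
\end{proof}

A \emph{trivial cluster} is a single site with $U_k^\circ=e_k$ and $\mu_k^\circ=\omega_k$. When $n^\flat\le0$ we use trivial clusters and $W^\flat=0$, and exclude nothing. For every cluster, $\hat\mu_k^\circ(\omega)$ denotes the value of $\mu^\circ_k$ at the point $I^{*\flat}(\omega)$ used in its construction.

\section{Iteration and Convergence}

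Let $z^0(\omega)$ be the initial datum in the coordinates $z$, and let $\Pi_N$ be the projection onto $|k|\le N$. At stage $0$ no site is active, $W=0$, and all clusters are trivial. At stage $n$ we have a family of boxes of level $L_n$, each contained in a box of the previous stage. Each box carries an approximation with the following properties.

\begin{itemize}
\item[(H1)] $\|E\|\le\eta_n^2$, and $\|\cR_k\|_k\le\eta_n^{1/2}$ for inactive $|k|\le L_n$.
\item[(H2)] $\|\Pi_{L_n}z^0-W(q)\|\le\eta_n^{3/2}$.
\item[(H3)] For $n\ge1$ the active sites are those with $|j|\le N_n=L_{n-1}^{1+(m+2)h}$. A site activated in step $i$ has $\rho_k=\eta_i$. During step $i$, the series $W$ and the active frequencies change by at most $\eta_i^{1-\delta}$, the point $q$ by at most $\eta_i^{1/3}$, and $\cN$ by at most $L_i^{-M}$.
\item[(H4)] $\Z^d$ is partitioned into clusters, each trivial or given by Proposition \ref{clus} in some step $i<n$. The non-trivial clusters that meet $|j|\ge L_n/8$ come from step $n-1$. The differences $U_k-U_k^\circ$ and $\hat\mu_k-\hat\mu_k^\circ$ are sums of corrections. Those made in step $i$ add up to at most $L_i^{-M}$ on the domain of stage $i+1$.
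\item[(H5)] Everything constructed in step $i$ involves only indices, components and variables $\omega_j$ with $|j|\le2^{m+3}L_{i+1}$.
\end{itemize}
Stage $0$ has these properties if $C_*$ is large. In (H3), a new coordinate of $q$ is counted as a change from zero.

\begin{lemma}\label{ND}
Properties {\rm(A1)} and {\rm(A2)} hold at stage $n$. They also hold at every moment of step $n$, as long as the clusters and changes introduced so far obey the bounds in {\rm(H3)--(H5)} with $i=n$.
\end{lemma}

\begin{proof}
Write $U=(1+T)O$, with $O$ given by the present clusters. By Proposition \ref{clus}(3), a correction made in step $i$ changes $T$ by at most $CL_i^{\tau_1-M}$. So $\|T\|\le\frac12$ and $\|U^{\pm1}\|\le L^C$. The rest of (A1) follows by summing the changes; note that the changes of $\mu_k$ on the whole domain are listed in the proof of Lemma \ref{IL} and are at most $L_i^{-M}$.

The upper bound in (A2) follows from Cauchy's estimate. The functions $\hat\mu_j^\circ-\omega_j$ are bounded on balls of radius $L^{-\tau_1}$. The corrections of step $i$ have derivatives of order at most $K+1$ bounded by $L_i^{2(K+1)B-M}$.

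For the lower bound, fix a point $\omega^1$ of the box. Choose $j_0$ maximizing $|\bn_j|\la j^{\tau_3}$, where $\tau_3$ is fixed below. Put $J=\la{j_0}$ and renormalize so that $\bn_{j_0}=1$. Then
\begin{equation}\label{wt}
|\bn_j|\le(J/\la j)^{\tau_3}\qquad\text{for all }j.
\end{equation}
Let $\cC$ be the cluster of $j_0$. Choose a real $v$ supported on $\cC$, with $|v|_\infty\le1$, such that $|\sum_{j\in\cC}\bn_jv_{\varpi(j)}|\ge c$ for all permutations $\varpi$ of $\cC$. This is possible, since each of the at most $p!$ conditions removes a thin slab from the cube. We split the dependence of $\bn\cdot\hat\mu(\omega^1+tv)$ on $t$ into three parts.

\textbf{Part 1. Neighbouring clusters.} Let $F(t)$ be the sum of $\bn_j\hat\mu_j^\circ(\omega^1+tv)$ over $\cC$ and over the non-trivial clusters that lie within their own distance $R$ of $\cC$. We claim that
\begin{equation}\label{jet}
\max_{1\le l\le K}|F^{(l)}(0)|\ge cJ^{-\tau_4},
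\end{equation}
with $\tau_4$ independent of $\tau_3$. If only a trivial cluster occurs, then $F'=v_{j_0}$ and the claim is clear.

Otherwise the non-trivial clusters come from at most two consecutive steps $i$, with $L_i\le10J$, and the variables in $\cC$ are high for them. Altogether the clusters contain at most $J^{\beta/2}$ sites, on which $|\bn_j|\le2$. By Proposition \ref{clus}(1), at most $2p$ of these sites are in clusters of size greater than one. By Proposition \ref{clus}(4), Lemma \ref{alg} applies with $t_0=J^{2\beta-\alpha}$ and $w=CJ^{-\alpha}$. Hence for every small $g$ there is a $t$ with
$$|t|\le3Kg,\qquad|F(t)-F(0)|\ge c(t_0g)^K .$$
On the other hand $F-F(0)$ is holomorphic and $O(J^\beta)$ for $|t|\le g_0=J^{-\tau_1-1}$. Taylor's formula gives
$$c(t_0g)^K\le C\max_{1\le l\le K}|F^{(l)}(0)|+CJ^\beta(g/g_0)^{K+1}.$$
Taking $g=J^{-\tau}$ with $\tau$ large proves \eqref{jet}.

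\textbf{Part 2. Distant clusters.} Any other $\hat\mu_j^\circ$ depends on $t$ only if a variable in $\cC$ is low for its cluster. Then $\la j\ge\max(J^2,L_0)$, and the derivatives of order at most $K$ are $O(\la j^{K\tau_1})$. Take $\tau_3=2(K\tau_1+\tau_4+d+1)$. By \eqref{wt}, these terms contribute at most
$$C\sum_{\la j\ge\max(J^2,L_0)}\la j^{K\tau_1-\tau_3/2}\ll J^{-\tau_4}.$$

\textbf{Part 3. Corrections.} By (H5), those of step $i$ depend on $t$ only if $J\le L_i^2$. They then contribute at most $L_i^{3d+2\tau_3+2KB-M}$. Since $M$ is large, the sum over $i$ is much smaller than $J^{-\tau_4}$.

Thus \eqref{jet} holds for $\bn\cdot\hat\mu$ as well. Since $J\le2L^2$ and $|\bn|_\infty\le J^{\tau_3}$, this is (A2).
\end{proof}

\begin{lemma}[Iterative lemma]\label{IL}
Suppose that the stages $0,\dots,n$ have been constructed. After discarding a set of probability at most $(m+1)/L+1/L^\flat$, one can construct stage $n+1$. The term $1/L^\flat$ is absent if $n^\flat\le0$. Moreover, let $\cW_n(\varphi)=W(e^{\ii\varphi}q)$, where $(e^{\ii\varphi}q)_k=e^{\ii\be_k\cdot\varphi}q_k$. Then for real $\omega$ and $\varphi$,
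\begin{equation}\label{incr}
\|\cW_{n+1}(\varphi)-\cW_n(\varphi)\|_r\le\eta_n^{3/2-2\delta}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Extending the frame.} Apply Proposition \ref{clus} to each box of stage $n^\flat$. Discard the boxes of stage $n$ that do not meet the set $\mathcal E$ of their ancestor. The total loss is at most $1/L^\flat$. In each other box choose $\omega^0\in\mathcal E$. The present domain lies inside the ball of Proposition \ref{clus}(2), because $B>\tau_1$ and $|I^*-I^{*\flat}|\le C(\eta^\flat)^{1/3}$.

Let $\mathcal O$ be the smallest set that contains the ball $|j|\le L/2$ and contains every old or new cluster that it meets. Let $R_-$ be the radius $R$ of the previous step. A ball of radius $R_-^3$ contains fewer than $2p$ sites of old or new clusters of size greater than one, and $2p^2R^2<R_-^3$. So a chain of overlapping clusters starting near $|j|=L/2$ has diameter less than $R_-^3$. Hence $\mathcal O\subset\{|j|\le L\}$. Also $\mathcal O$ contains all the active sites.

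Keep the columns and frequencies indexed by $\mathcal O$. Outside $\mathcal O$ replace them by the new $U_k^\circ,\mu_k^\circ$, with trivial clusters beyond the shell. Evaluating $\mu_k^\circ$ at $I^*$ instead of $I^{*\flat}$ is a correction of size at most $L^C(\eta^\flat)^{1/3}\ll L^{-M}$.

By (H3), $\cA-\cA^\flat$ and the changes of the frequencies in $\cZ^\flat$ are $O((\eta^\flat)^{1-\delta})$. So a new column has error at most $L^C(\eta^\flat)^{1-\delta}$. Pass to level $L_{(1)}$. By \eqref{tan}, an active column has error at most $L^C\eta^{2-1/\chi}\le\eta$. Together with (H1), this gives
$$\|\cR_k\|_k\le\varepsilon_0:=(\eta^\flat)^{1/2}=L^{-2M}\qquad\text{for }|k|\le\Gamma_0 .$$

\textbf{Step 2. Correcting the inactive columns.} Let $0\le i<m$. Suppose that at level $L_{(i+1)}$ we have $\|\cR_k\|_k\le\varepsilon_i$ for $|k|\le\Gamma_i$, where $\eta\le\varepsilon_i\le\varepsilon_0$. Apply Lemma \ref{hom}, with $\Gamma=\Gamma_i$, to $G=U^{-1}\cR_{k_0}$ for all inactive $|k_0|\le\Gamma_{i+1}$. Since $k_0$ is inactive, $G^0=\nu e_{k_0}$ with $\nu$ of weight zero. Replace $U_{k_0}$ by $U_{k_0}+UY$ and $\mu_{k_0}$ by $\mu_{k_0}+\nu$. By \eqref{conj} the new error is
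$$UG'+\cR Y-\nu UY,$$
of norm at most
$$L^C(\eta\varepsilon_i+\varepsilon_i^2)\le\varepsilon_{i+1}:=\max(\varepsilon_i^{3/2},\eta).$$
The errors of the active columns do not change. The corrections are at most $L^C\varepsilon_0\ll L^{-M}$.

The frame is block diagonal, and equal to the identity outside $|k|\le2\Gamma_0$. So $Y$ and $\nu$ involve only the variables allowed by (H5). The same remark applies below.

Since $m=n_0+2$, we have $\varepsilon_m=\eta$. Thus at level $L_{(m+1)}$,
\begin{equation}\label{Reta}
\|\cR_k\|_k\le\eta\qquad\text{for }|k|\le4L_+ .
\end{equation}

From now on we also sum over indices, and each such sum costs at most $L^{3d/\sigma}$. We write $x\lessdot y$ for $x\le L^{C+50d/\sigma}y$. Since $L^{50d/\sigma}=\eta^{-\delta/2}$ and $A$ is large, this implies $x\le\eta^{-2\delta/3}y$. In each estimate below at most a few sums are nested, so the losses stay within this bound.

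\textbf{Step 3. Activating new sites.} Let $N_{n+1}=L_{(m+2)}$. Call $k$ \emph{old} if it is active, and \emph{new} if it is inactive with $|k|\le N_{n+1}$. Put $\rho_k=\eta$ for new $k$, and
$$W^1=W+\eta\sum_{k\text{ new}}\zeta_kU_k .$$
The frequencies are unchanged, and $\cZ$ now includes the new variables. To move the base point, put
$$y=U(q)^{-1}\big(\Pi_Lz^0-W(q)\big),\qquad q_k^1=q_k+y_k/\rho_k\quad(|k|\le N_{n+1}),$$
where $q_k=0$ for new $k$. By (H2), $\|y\|\le L^C\eta^{3/2}$ at level $L_{(m+1)}$, and $|q^1-q|_\infty\le L^C\eta^{1/2}$. So the domain of level $L_{(m+2)}$ around $q^1$ lies inside the previous domain. The resulting correction of $\hat\mu$ is at most $L^C\eta^{1/2}$.

With $q^t=q+t(q^1-q)$,
\begin{equation}\label{shift}
W^1(q^1)-W(q)=\sum_{k\text{ old}}y_k\int_0^1U_k(q^t)\,\dd t+\sum_{k\text{ new}}y_kU_k(q^1).
\end{equation}
By Lemma \ref{norm}(ii), at level $L_{(m+2)}$ we have $\|U(q^t)-U(q)\|\lessdot\eta^{1/2}$ and $\|(1-\Pi_{N_{n+1}})y\|\le\eta^2$. Therefore
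\begin{equation}\label{mis}
\|\Pi_Lz^0-W^1(q^1)\|\lessdot\eta^2 .
\end{equation}
The new error is
$$E^1=E+\eta\sum_{k\text{ new}}\zeta_k\cR_k+\big(X(W^1)-X(W)-\cA(W^1-W)\big).$$
By \eqref{Reta}, $\|E^1\|\lessdot\eta^2$.

Pass to level $L_{(m+3)}$. Old scales are at least $\eta^{1/\chi}$. So the old active columns and $\cN$ change by $\lessdot\eta^{1-1/\chi}$, which is much smaller than $L^{-M}$. The other columns do not change. Use \eqref{tan} for the active columns, and \eqref{Reta} with $\|\cA(W^1)-\cA(W)\|\lessdot\eta$ for the others. We obtain
\begin{equation}\label{R1}
\|\cR^1_k\|_k\lessdot\eta\qquad\text{for }|k|\le4L_+ .
\end{equation}

\textbf{Step 4. The Newton step.} Let $U,\cZ,\cA$ now belong to $W^1$. Apply Lemma \ref{hom} to $G=U^{-1}E^1$, with $k_0=\emptyset$ and $\Gamma=4L_+$. The part of charge zero has the form $G_k^0=\rho_k\nu_k\zeta_k$ for active $k$, and vanishes for the other $k$. Here $\nu_k=-\nu_{-k}$ has weight zero and $|\rho_k\nu_k|\lessdot\eta^2$. Put
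$$W^+=W^1+UY,\qquad\mu_k^+=\mu_k+\nu_k,\qquad\cZ'=\sum_k\nu_k\zeta_k\partial_k .$$
Then $\cZ'W^1=UG^0$, and \eqref{conj} gives
$$E^+=UG'+\cR^1Y-\cZ'(UY)+\big(X(W^+)-X(W^1)-\cA UY\big).$$
We have $\|Y\|\lessdot\eta^2$ and $|\nu_k|\lessdot\eta$. At level $L_{(m+5)}=L_+$, \eqref{R1} and Lemma \ref{norm} give
$$\|E^+\|\lessdot\eta^3 .$$
The active columns, the matrix $\cN$ and the errors of the inactive columns change by $\lessdot\eta$. Since $\chi\le1.1$, (H1) holds at stage $n+1$.

By \eqref{mis}, the bound on $UY$, and $\|(\Pi_{L_+}-\Pi_L)z^0\|\le\eta^2$, the new mismatch is $\lessdot\eta^2$. This gives (H2). Properties (H3)--(H5) were checked along the way. Lemma \ref{hom} was used $m+1$ times, which accounts for the discarded probability.

Finally, formula \eqref{shift} also holds after a rotation by $e^{\ii\varphi}$. So $\cW_{n+1}-\cW_n$ has norm $\lessdot\eta^{3/2}$ at level $L_+$. Passing to the norm of $h^r$ costs $L_+^r\le\eta^{-\delta}$, and \eqref{incr} follows.
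\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The total discarded probability is $O(1/L_0)\le\epsilon^c$. Let $\omega$ belong to a box of every stage. By \eqref{incr}, $\cW_n$ converges uniformly to a continuous map $\cW$ with values in $h^r$. By (H4), each $\hat\mu_j$ converges to a real $\mu_j$, with $|\mu_j-\omega_j|\le\epsilon^c$. The symmetries give $\cW_{-k}=\overline{\cW_k}$.

The function $t\mapsto\cW_n(\varphi+\hat\mu t)$ solves $\dot z=\ii X(z)$ up to the error $E$, which tends to zero. Passing to the limit in the integral equation of each coordinate, we see that $\cW(\varphi+\mu t)$ is a solution. By (H2), $\cW(0)=z^0$. Since $r>d/2$, the equation is locally well posed in a small ball of $h^r$. So $\cW(\mu t)$ is the solution of the Cauchy problem, and it is global.

In step $0$ we have $U=1$ and $W^1(e^{\ii\varphi}q^1)=e^{\ii\varphi}\Pi_{L_0}z^0$. Therefore
$$\|\cW(\varphi)-e^{\ii\varphi}z^0\|_r\le C\eta_0^{2-2\delta}+C\eta_1^{3/2-2\delta}\le\epsilon^{1+c},$$
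because $\eta_0^{3/2}=C_*\epsilon$ and $\chi(3/2-2\delta)>3/2$. This proves (3).

It remains to prove the independence. Fix a finitely supported integer vector $\bn\ne0$, and take $n$ so large that its support is active. By Lemma \ref{small}, outside a set of probability $L_n^{-b}$ we have $|\bn\cdot\hat\mu|\ge L_n^{-2KB}$ at stage $n$. The later corrections are $O(|\bn|L_n^{-M})$. Letting $n\to\infty$ shows that $\bn\cdot\mu=0$ only on a null set. There are countably many $\bn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Run the same iteration without (H2). In Step 3 of Lemma \ref{IL}, take $y_k=z_j^0$ for new $k=(j,\pm)$, and $y_k=0$ otherwise. Since $s\ge2A$, we have $|y_k|\le\eta_n^{3/2}$, so all the other estimates persist. We obtain $\cW$ and $\mu$ satisfying (1).

Let $k=(j,+)$ be active. Then $\rho_kq_{\pm k}=z_j^0$, so
$$\partial_{\varphi_j}\cW_n=\ii z_j^0\big(e^{\ii\varphi_j}U_k-e^{-\ii\varphi_j}U_{-k}\big)\qquad\text{at }\zeta=e^{\ii\varphi}q .$$
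Hence the Fourier coefficient of $(\cW_n)_k$ at $\be_j$ is
$$z_j^0\big(U_{kk}^0-q_k^2U_{k,-k}^{2\be_j}\big).$$
The column $U^\circ_{-k}$ does not depend on $\zeta_{\pm k}$, and all the corrections together are $o(1)$. So Proposition \ref{clus}(3) gives (2).

Suppose that $\cW(\varphi)=\cW(\varphi')$. By uniqueness for the Cauchy problem and Kronecker's theorem, $\cW$ is invariant under translation by $\varphi'-\varphi$. Its Fourier coefficients at all the $\be_j$ are nonzero, so $\varphi'=\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For a fixed datum, the probabilities of failure in Theorem \ref{T1} are summable in $i$. Apply the Borel--Cantelli lemma, and then Fubini's theorem. The relevant set is Borel, by continuous dependence of local solutions on $\xi$ and on the datum.
\end{proof}

\section{Appendix}

\begin{lemma}\label{alg}
Let a set of $N$ indices be split into blocks, with at most $2p$ indices in blocks of size greater than one. For each block, let $H(t)$ be a matrix holomorphic in $|t|\le t_0\le\frac12$, with
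$$\|H(t)-\diag(c_j+v_jt)\|\le w,\qquad|v_j|\le1,\qquad|c_j-c_{j'}|\le1 .$$
Let $|\bn_j|\le2$, and assume that $|\sum_j\bn_jv_{\varpi(j)}|\ge c_0$ for every permutation $\varpi$ that preserves the blocks. Assume that $Nw/t_0$ is small enough in terms of $p$ and $c_0$.

Then for each $y\in\mathbb C$ there are at most $K$ points with the following property. If $0<g<1$, $|t|\le t_0/2$, and $t$ is at distance at least $g$ from these points, then
$$\Big|\sum_j\bn_j\lambda_j(t)-y\Big|\ge c(t_0g)^K$$
for every labelling $\lambda_j(t)$ of the eigenvalues within the blocks. Here $c$ depends only on $p$ and $c_0$.
\end{lemma}

\begin{proof}
There are at most $K$ permutations $\varpi$. Put
$$F_\varpi=\sum_j\bn_j\lambda_{\varpi(j)}-y,\qquad F^0_\varpi=\sum_j\bn_j(c_{\varpi(j)}+v_{\varpi(j)}t)-y .$$
The product $F=\prod_\varpi F_\varpi$ is symmetric in the eigenvalues of each block, so it is holomorphic. Each $F_\varpi^0$ is affine, with slope of modulus at least $c_0$. Choose $t_1\in[t_0/2,t_0]$ such that the circle $|t|=t_1$ is at distance at least $t_0/(8K)$ from all their roots.

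By the Bauer--Fike theorem and continuity, at each $t$ the eigenvalues can be labelled so that $|\lambda_j-c_j-v_jt|\le4pw$. On the circle this gives
$$|F_\varpi-F_\varpi^0|\le8pNw\le|F^0_\varpi|/(10K).$$
Hence $|F-\prod F_\varpi^0|\le\frac12\prod|F_\varpi^0|$ there. By Rouch\'e's theorem $F$ has at most $K$ zeros in the disc, and $|F|\ge ct_0^K$ on the circle. Divide $F$ by the linear factors of these zeros and apply the minimum principle. We get $|F(t)|\ge c(t_0g)^K$ at distance at least $g$ from the zeros.

The factors $F_\varpi$ differ from one another by at most $C$, since at most $2p$ indices are permuted. So if one factor has modulus at most $1$, all the others are bounded, and that factor is at least $c|F(t)|$ in modulus. This proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

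\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert and R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, arXiv:2502.17969.

\bibitem{BFG} J. Bernier, E. Faou and B. Gr\'ebert, \emph{Long time behavior of the solutions of NLW on the $d$-dimensional torus}, Forum Math. Sigma \textbf{8} (2020).

\bibitem{BGR} J. Bernier, B. Gr\'ebert and T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

\bibitem{BP} J. Bernier and M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

\bibitem{BB} M. Berti and P. Bolle, \emph{Quasi-periodic solutions of nonlinear wave equations on the $d$-dimensional torus}, EMS, 2020; arXiv:1906.06767.

\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile and M. Procesi, \emph{Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, arXiv:2412.02648.

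\bibitem{BMP} L. Biasco, J. E. Massetti and M. Procesi, \emph{Small amplitude weak Sobolev almost periodic solutions for the 1d NLS}, arXiv:2106.00499.

\bibitem{BouB} J. Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Ann. of Math. Stud. 158, Princeton, 2005.

\bibitem{Bou05} J. Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. \textbf{229} (2005), 62--94.

\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. \textbf{7} (1973), 345--356.

\bibitem{C} H. Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation}, arXiv:2103.14777.

\bibitem{CLSY} H. Cong, J. Liu, Y. Shi and X. Yuan, \emph{The stability of full dimensional KAM tori for nonlinear Schr\"odinger equation}, J. Differential Equations \textbf{264} (2018); arXiv:1705.01658.

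\bibitem{CWW} H. Cong, X. Wu and Y. Wu, \emph{The existence of full dimensional tori for $d$-dimensional nonlinear Schr\"odinger equation}, arXiv:2106.13160.

\bibitem{CY} H. Cong and X. Yuan, \emph{The existence of full dimensional invariant tori for 1-dimensional nonlinear wave equation}, arXiv:1905.08398.

\bibitem{EK} L. H. Eliasson and S. B. Kuksin, \emph{KAM for the nonlinear Schr\"odinger equation}, Ann. of Math. \textbf{172} (2010), 371--435.

\bibitem{FM} R. Feola and J. E. Massetti, \emph{On the control of high Sobolev norms for the wave equation on $\T^d$ over exponentially long times}, arXiv:2606.15939.

\bibitem{FS} J. Fr\"ohlich and T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. \textbf{88} (1983), 151--184.

\bibitem{K87} S. B. Kuksin, \emph{Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum}, Funct. Anal. Appl. \textbf{21} (1987), 192--205.

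\bibitem{K04} S. B. Kuksin, \emph{Fifteen years of KAM for PDE}, Amer. Math. Soc. Transl. Ser. 2, \textbf{212} (2004), 237--258.

\bibitem{L} R. de la Llave, A. Gonz\'alez, \`A. Jorba and J. Villanueva, \emph{KAM theory without action-angle variables}, Nonlinearity \textbf{18} (2005), 855--895.

\bibitem{NG} H. Niu and J. Geng, \emph{Almost periodic solutions for a class of higher dimensional beam equations}, Nonlinearity \textbf{20} (2007), 2499--2517.

\bibitem{P} J. P\"oschel, \emph{On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1537--1549.

\bibitem{R} H. R\"ussmann, \emph{Invariant tori in non-degenerate nearly integrable Hamiltonian systems}, Regul. Chaotic Dyn. \textbf{6} (2001), 119--204.

\bibitem{TL} Z. Tong and Y. Li, \emph{Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations}, arXiv:2610.22072.

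\bibitem{W} C. E. Wayne, \emph{Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory}, Comm. Math. Phys. \textbf{127} (1990), 479--528.

\end{thebibliography}

\end{document}
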